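\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Jord}{Jord}
\DeclareMathOperator{\SJord}{SJord}
\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Rev}{Rev}
\DeclareMathOperator{\Mag}{Mag}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\T}{\mathsf{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
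\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title[Special identities of Jordan algebras]{All special identities of Jordan algebras\\ follow from the identity of Glennie}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glennie found an identity of degree $8$ that holds in all special Jordan algebras but not in all Jordan algebras. We prove that, over a field of characteristic zero, it implies every other such identity, in any number of variables. In particular, the variety generated by the special Jordan algebras is finitely based. The proof computes the homology of certain right modules over the Jordan operad by evaluating them on odd generators, where Bott's theorem applies.
\end{abstract}

\maketitle

\section{Introduction}

Jordan algebras are the commutative algebras satisfying
\[
(a^2b)a=a^2(ba).
\]
Every associative algebra becomes one under the product $\frac12(a\cdot b+b\cdot a)$, and subalgebras of the algebras so obtained are called \emph{special}. A \emph{special identity}, or \emph{s-identity}, is an element of a free Jordan algebra that vanishes identically on all special Jordan algebras. By the theorems of Shirshov \cite{Shi} and Macdonald \cite{Mac}, there is no nonzero s-identity in three variables that has degree at most one in one of them. Albert and Paige \cite{AP} showed that nonzero s-identities do exist, and Glennie \cite{Gl} found explicit ones, of degrees $8$ and $9$. Put $\{a,b,c\}=(ab)c+(cb)a-(ac)b$ and $U_ab=\{a,b,a\}$. The identity of degree $8$ is
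\[
G_8=g(x,y,z)-g(y,x,z),\qquad g(x,y,z)=2\{U_xU_yz,z,xy\}-U_xU_yU_z(xy).
\]

Further s-identities were found by Thedy, Shestakov and others; see \cite{McS,McT} for these and for their role in the structure theory. To find a basis of all s-identities is to answer the question that the Jordan axioms left open: what are the laws of the symmetrized product? The strongest results that we know of are due to Sverchkov, who derived from Glennie's identity first the so-called commutator s-identities \cite{Sv1}, and then all s-identities in three variables~\cite{Sv2}. Computer studies in low degrees go back to Hentzel \cite{He}. The multilinear components of the free Jordan algebra are now known up to degree $10$ \cite{DH}, and those of the free special Jordan algebra up to degree $12$ \cite{MS}. To our knowledge, it has remained open whether the s-identities have a finite basis at all.

In this paper, we prove that \emph{over a field of characteristic zero, every s-identity is a consequence of $G_8$} (Theorem \ref{th:main}). The proof uses no computer calculations.

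Our starting point is an idea from the work of Dotsenko and Hentzel \cite[Sec.~3]{DH} on the conjecture of Kashuba and Mathieu \cite{KM}. They regard a construction on free Jordan algebras as a right module over the Jordan operad. Its homology is then an analytic functor of the generators, and so statements about it pass from algebras to superalgebras. We use this principle in the opposite direction. Generators of the s-identities form a homology group of a right module, and we study this group on purely odd generators. There the free associative algebra, filtered by the number of Jordan factors, is described by vector bundles on a projective space. The two identities of Glennie show up as two classes in the second cohomology of these bundles.

Three other ideas are borrowed. The passage from filtered associative algebras to Poisson superalgebras is the double of Kantor \cite{Ka}, combined with quantization as in the work of Shestakov \cite{She}. The plan of finding the relations of a subalgebra by filtering the quotient of the ambient algebra and applying Bott's theorem was used for $2\times2$ minors by Huang, Perlman, Polini, Raicu and Sammartano \cite{HPPRS}. Finally, we use cyclic symmetry \cite{GK}, which was applied to free Jordan algebras in \cite{KM}.

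Section \ref{sec:operads} introduces the homology of right modules. Section \ref{sec:double} constructs the modules $\Gamma_k$ that model the free associative algebra, and Section \ref{sec:odd} bounds their homology. In Section \ref{sec:generators}, we deduce the theorem.

\section{Operads, right modules and superalgebras}\label{sec:operads}

The theorem concerns ranks of matrices with rational entries, so we may work over $\mathbb{C}$. A sequence $M=\{M(n)\}$ of $S_n$-modules defines an analytic functor
\[
M(Z)=\bigoplus_n M(n)\otimes_{S_n}Z^{\otimes n}
\]
on superspaces. We call $n$ the \emph{weight}, and we disregard an overall change of parity of $M(n)$. General formulas are written for even arguments; they extend to all arguments by polarization and the Koszul sign rule.

A partition $\lambda$ of $n$ \emph{occurs} in $M$ if the corresponding irreducible module occurs in $M(n)$. If $V$ is purely odd, with underlying vector space $W$, each occurrence of $\lambda$ contributes to $M(V)$ the Schur module $\Sch_{\lambda'}W$ of the transposed partition. Thus $M(V)$ determines $M(n)$ for $n\le\dim W$. We write $o(\lambda)$ for the number of boxes of $\lambda$ outside its first column, and call $\lambda$ \emph{thin} if
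\[
\lambda_3\le1\quad\text{and}\quad o(\lambda)\le4.
\]

Let $\Jord$ be the Jordan operad and $\Ass$ the operad of unital associative algebras. The image of $\Jord\to\Ass$ is denoted by $\SJord$. Its kernel $\SI$ is the ideal of s-identities. All four are right $\Jord$-modules: one can substitute Jordan elements for their variables. For a right module $M$, homomorphisms and derivations of the free superalgebra $\Jord(Z)$ act on $M(Z)$; see \cite{Fr} for the general theory.

\begin{proposition}\label{prop:res}
There is an analytic functor $X=X_0\oplus X_1\oplus\cdots$ of $V$ with finite-dimensional components, and a natural odd differential $\partial$ of homological degree $-1$ on the superalgebra $\Jord(X)$, with the following properties.
\begin{enumerate}
\item The homology of $\Jord(X)$ is $X_0=V$, and $X_{\ge1}$ lies in weights at least $2$.
\item The spaces $X_1\cong\Sym^2V$ and $X_2\cong\Sym^3V\otimes V$ are spanned by the polarizations of an odd symbol $w(x)$ and an even symbol $r(x,y)$, with
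\[
\partial w(x)=x^2,\qquad \partial r(x,y)=(w(x)y)x-w(x)(yx).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Mag$ be the free operad on a commutative product. A multilinear component of the complex $\Mag(V\oplus X_1)$ is a direct sum over binary trees. The summand of a tree is a tensor product of acyclic two-term complexes, one for each pair of sibling leaves. So the homology of this complex is $V$. For $E=\ker(\Mag\to\Jord)$, it follows that
\[
H_1(\Jord(V\oplus X_1))\cong H_0(E(V\oplus X_1)).
\]
The ideal $E(V)$ is generated by the values of the linearized Jordan identity, and such a value is a boundary if one of its arguments is a product. Hence the left-hand side is generated, under multiplications, by the cycles $\partial r(x,y)$, and adjoining $X_2$ kills it. We then kill the homology in degrees at least $2$, one weight at a time, by adjoining generators of degrees at least $3$.
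\end{proof}

For a right module $M$, we define analytic functors $\T_i(M)$ of $V$ by
\[
\T_i(M)(V)=H_i(M(X),\partial).
\]
A short exact sequence of right modules gives a long exact sequence of these functors. The functor $\T_0(M)$ is the quotient of $M$ by all results of substituting a product for a variable. By induction on weight, elements that span $\T_0(M)$ generate $M$. By the K\"unneth formula, the right module $\Lambda^k\Jord\colon Z\mapsto\Lambda^k(\Jord(Z))$ satisfies
\begin{equation}\label{eq:free}
\T_0(\Lambda^k\Jord)(V)=\Lambda^kV,\qquad \T_i(\Lambda^k\Jord)=0\quad(i>0).
\end{equation}
The case $k=1$ gives
\begin{equation}\label{eq:shift}
\T_0(\SI)\cong\T_1(\SJord).
\end{equation}

\begin{proposition}\label{prop:ass}
Only thin partitions occur in $\T_1(\Ass)$.
\end{proposition}

\begin{proof}
We have $H_0(\Ass(X))=\Lambda V$. This algebra is Koszul. Its minimal model has generators $\Sym^{j+1}V$ in degree $j$; it begins with $V\oplus X_1$, and the differentials of the generators of degree $2$ are the polarizations of $\kappa(x)=[x,w(x)]$. Therefore the classes $\kappa(x)$ generate the $\Lambda V$-bimodule $H_1(\Ass(X))$. In $\Ass(X)$, we have $\partial r(x,y)=\pm\frac14[\kappa(x),y]$. So $\T_1(\Ass)(V)$ is a quotient of $\Sym^3V\otimes\Lambda V$, in which only the partitions $(3,1^j)$ and $(4,1^j)$ occur.
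\end{proof}

\section{The Kantor double and the free associative algebra}\label{sec:double}

Let $F_k\subset\Ass$ be the span of the associative products of at most $k$ elements of $\SJord$, and put $B_k=F_k/F_{k-1}$. Jordan elements anticommute modulo Jordan elements, so multiplication gives a surjection of right modules $\Lambda^k\Jord\to B_k$.

Let $\Pi(Z)=\Sym(\Lie(Z\oplus dZ))$ be the free unital Poisson superalgebra on $Z\oplus dZ$, where $dZ$ is a copy of $Z$ of the opposite parity. We extend $d$ to an odd derivation of both operations, with $d^2=0$. Thus $\Pi$ is the operad of Poisson algebras with a differential. The \emph{order} of a monomial is the number of its letters from $dZ$ minus twice the number of its brackets. We write $\Pi_k$ for the part of order $k$.

\begin{proposition}\label{prop:double}
The product
\begin{equation}\label{eq:star}
a*b=ab+\tfrac12\{da,db\}
\end{equation}
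defines a morphism of operads $\SJord\to\Pi$, which makes each $\Pi_k$ a right $\Jord$-module. The morphism of right modules
\[
\Lambda^k\Jord\to\Pi_k,\qquad a_1\wedge\dots\wedge a_k\mapsto da_1\cdots da_k,
\]
factors through $B_k$.
\end{proposition}

\begin{proof}
It is enough to consider even $Z$. In $\Ass(Z\oplus dZ)=U(\Lie(Z\oplus dZ))$, let $A_k$ be the span of the products of Lie monomials of total order at most $k$. By the Poincar\'e--Birkhoff--Witt theorem, $A_k/A_{k-1}=\Pi_k(Z)$, and the supercommutator maps $A_k\otimes A_l$ to $A_{k+l-2}$, inducing the Poisson bracket. Splitting by parity, we get $A_1/A_{-1}=\Pi_0(Z)\oplus\Pi_1(Z)$.

Now forget the parity. The space $A_1$ is closed under the ordinary symmetrized product, and $A_{-1}$ is an ideal of this Jordan algebra. The product in the quotient is
\[
(a_0+a_1,\ b_0+b_1)\mapsto\bigl(a_0b_0+\tfrac12\{a_1,b_1\}\bigr)+(a_1b_0+a_0b_1).
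\]
It sends $(a+da,\ b+db)$ to $a*b+d(a*b)$. Consider the homomorphism of ungraded algebras $\Ass(Z)\to\Ass(Z\oplus dZ)$ given by $z\mapsto z+dz$. It maps a Jordan element into $A_1$, with class $a+da$ modulo $A_{-1}$, where $a$ is the same element computed with the product $*$. This proves the first claim. The homomorphism also maps $F_k$ to $A_k$, which proves the second.
\end{proof}

We use the same letter for a Jordan element and its image in $\Pi$. Recall that $D_{a,b}\colon y\mapsto a(by)-b(ay)$ is a derivation of any Jordan algebra. Expanding \eqref{eq:star}, we find
\begin{equation}\label{eq:inner}
2D_{a,b}y=\{da\,db,y\}+d\{a,b\}\,dy,\qquad 2\,d(D_{a,b}y)=\{da\,db,dy\}.
\end{equation}

To describe the image of $B_k$, we adjoin to $\Pi(Z)$ one more free Poisson generator $c$, which is even, of weight $0$ and of order $-1$. Call the result $\widehat\Pi(Z)$. It has an odd Poisson derivation $\delta$ given by
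\[
\delta z=c\,dz,\qquad \delta(dz)=0,\qquad \delta c=0\qquad(z\in Z).
\]
This derivation has square zero and preserves the order. So each $\widehat\Pi_k$ is a cochain complex of analytic functors, graded by the degree in $c$. We put
\[
\Gamma=\bigoplus_k\Gamma_k,\qquad \Gamma_k=H^0(\widehat\Pi_k,\delta)\subset\Pi_k.
\]
Then $\Gamma(Z)$ is a Poisson subalgebra of $\Pi(Z)$. Induction using \eqref{eq:star} shows that $\delta a=c\,da$ and $\delta(da)=0$ for every Jordan element $a$. Hence $\delta$ commutes with Jordan substitutions, each $\Gamma_k$ is a right module, and we have morphisms of right modules
\begin{equation}\label{eq:maps}
\Lambda^k\Jord\twoheadrightarrow B_k\to\Gamma_k.
\end{equation}

\section{The case of odd generators}\label{sec:odd}

In this section, $V$ is purely odd of dimension $N\ge2$, so that $W=dV$ is even. Our goal is to bound $\T_i(\Gamma_k)$ for $i\le2$ and $k\ge4$.

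\subsection{Vector bundles on the projective space}

Put $\PP=\operatorname{Proj}\Sym W$ and $R=\ker(W\otimes\cO\to\cO(1))$. Twists are applied last, so that $\Lambda^aR(b)$ means $(\Lambda^aR)\otimes\cO(b)$. Contraction gives exact sequences
\begin{equation}\label{eq:contr}
0\to\Lambda^aR\to\Lambda^aW\otimes\cO\to\Lambda^{a-1}R(1)\to0.
\end{equation}
We use Bott's theorem \cite[Sec.~4.1]{We} in the following form. If $b+p\ge0$, then
\begin{equation}\label{eq:bott}
H^p(\Sch_\mu R(b))=
\begin{cases}
\Sch_{(\mu_1-1,\dots,\mu_p-1,\,b+p,\,\mu_{p+1},\dots)}W&\text{if }\mu_p>b+p\ge\mu_{p+1},\\
0&\text{otherwise},
\end{cases}
\end{equation}
where $\mu_0=\infty$.

A bundle $\cF$ is \emph{$q$-regular} if $H^p(\cF(q-p))=0$ for all $p>0$. For example, $\Lambda^aR$ is $1$-regular. We need the following facts about a $q$-regular bundle $\cF$ \cite[Sec.~1.8]{La}.
\begin{itemize}
\item It is $(q+1)$-regular, and $W\otimes H^0(\cF(q))\to H^0(\cF(q+1))$ is onto.
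\item It has a left resolution whose $j$-th term is a sum of copies of $\cO(-q-j)$.
\item Its tensor product with a $q'$-regular bundle is $(q+q')$-regular.
\end{itemize}

For $a\ge1$, let $K_a$ be the image of the Koszul differential on $\Sym W\otimes\Lambda^aW$. It is a graded $\Sym W$-module, generated by $\Lambda^aW$ in degree $a$. Put
\[
\cS=\bigoplus_j\Sym^jW\otimes\cO(j),\qquad \cK_a=\bigoplus_j(K_a)_j\otimes\cO(j).
\]
Then $\cS/\cK_1=\cO$, and we have exact sequences of $\cS$-modules
\begin{equation}\label{eq:koszul}
0\to\cK_{a+1}\to\cS\otimes\Lambda^aW(a)\to\cK_a\to0.
\end{equation}

\subsection{The sheaf associated to $\Gamma$}

Let $Z=V\oplus Y$, where $Y=0$ or $Y=X_{\ge1}$. Weights are counted with respect to $V$. The \emph{excess} of a monomial of $\widehat\Pi(Z)$ is its weight minus its order; it is preserved by $\delta$ and $\partial$.

Elements of $W$ have excess zero. Every other Lie monomial has an excess that is positive and not less than its order, and the Lie monomials of a given excess span a finite-dimensional space. So the part of $\widehat\Pi(Z)$ of excess $e$, graded by order, is a free $\Sym W$-module on finitely many generators of order at most $e$.

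Let $\cB$ be the sheaf on $\PP$ associated to the graded $\Sym W$-module $\Gamma(Z)$. We always work in one excess at a time. Then all our sheaves are coherent and $GL(W)$-equivariant, hence are vector bundles, and all filtrations are finite. The functors $\Sym$ and $\Lie$ of bundles are taken over $\cO$, in the super sense.

\begin{proposition}\label{prop:sheaf}\leavevmode
\begin{enumerate}
\item For $k\ge0$, we have $H^p(\cB(k))=H^p(\widehat\Pi_k(Z),\delta)$ in weights less than $N$.
\item The sheaf $\cB$ has a $\partial$-stable filtration whose associated graded complex is $\Sym\bigl(\Lie(\cL)(-2)\bigr)$, for a complex of $\cS$-modules
\begin{equation}\label{eq:L}
\cL=\cK_2\oplus\cS\otimes\bigl(R(2)\oplus Y(2)\oplus dY(1)\bigr).
\end{equation}
Here $R$ is regarded as an odd subbundle of $V\otimes\cO$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $0\ne\xi\in V$ and consider the chart where $s=d\xi$ is invertible. Complete $\xi$ to a homogeneous basis $\xi,z_1,z_2,\dots$ of $Z$, and put
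\[
\theta=\xi/s,\qquad \bar z_i=z_i-\theta\,dz_i=d(\xi*z_i)/s.
\]
This change of variables is invertible, so $\widehat\Pi(Z)[s^{-1}]$ is the free Poisson superalgebra on $s,dz_i,\bar z_i,\theta,c$, with $s$ inverted. We have $\delta\theta=c$, and $\delta$ kills the other new generators. Consider the odd derivation that sends $c$ to $\theta$ and kills the other generators. Its anticommutator with $\delta$ multiplies a monomial by its total degree in $\theta$ and $c$. Hence the localized complex has no cohomology in positive degrees, and
\begin{equation}\label{eq:local}
\Gamma(Z)[s^{-1}]=\Sym(\mathfrak l)[s^{-1}],\qquad \mathfrak l=\Lie\bigl(W\oplus\langle\bar z_i\rangle\oplus dY\bigr).
\end{equation}

Thus the sheaves associated to $\widehat\Pi(Z)$ form a right resolution of $\cB$. In excess $n-k$, after twisting by $k$, they are sums of bundles $\cO(b)$ with $b\ge2k-n$. For $n<N$, we have $b>-N$. These bundles then have no higher cohomology, and their sections form the weight $n$ part of $\widehat\Pi_k(Z)$. This proves (1).

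Let $I$ be the part of \eqref{eq:local} of positive excess, and put $O=(\Sym W)[s^{-1}]$. The ideal $I$ is generated by the kernel $\mathfrak l'$ of the projection of $\mathfrak l$ onto the abelian Lie algebra $W$, and it contains all brackets. Therefore $\bigoplus_jI^j/I^{j+1}=\Sym_O(I/I^2)$, and $I/I^2=O\otimes\mathfrak l'$ is a Lie superalgebra over $O$. The subalgebra $\mathfrak l'$ of a free Lie superalgebra is free \cite{Sht}. So the associated graded of the lower central series of $I/I^2$ is the free Lie superalgebra over $O$ on
\[
I/(I^2+\{I,I\})=O\otimes\mathfrak l'/[\mathfrak l',\mathfrak l'].
\]
These constructions do not depend on the chart and are preserved by $\partial$. Define $\cL$ so that $\cL(-2)$ is the sheaf associated to the last quotient. Since the bracket lowers the order by $2$, the associated graded of $\cB$ is $\Sym(\Lie(\cL)(-2))$. The operators $\{u,-\}$ for $u\in W$ are $O$-linear on the quotient and have order $-1$. They commute there with each other and with $\partial$, and give the action of $\cS$.

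It remains to identify $\cL$. The space $\mathfrak l'/[\mathfrak l',\mathfrak l']=H_1(\mathfrak l,\Sym W)$ is the kernel of the map from $\Sym W\otimes(W\oplus\langle\bar z_i\rangle\oplus dY)$ to $\Sym W$, so it equals
\[
K_2\oplus\Sym W\otimes\bigl(\langle\bar z_i\rangle\oplus dY\bigr).
\]
The same construction applied to $\Pi(Z)$ in place of $\Gamma(Z)$ gives, globally on $\PP$, the complex $\cK_2\oplus\cS\otimes(Z(2)\oplus dY(1))$. The natural map from $\cL$ to this complex sends $\bar z_i$ to $z_i$ if $z_i\in Y$, and to $z_i-(dz_i/s)\xi$ if $z_i\in V$. The latter elements form a local basis of $R$. So the map is injective, with image \eqref{eq:L}.
\end{proof}

For a complex of sheaves, we write $\HH_i$ for its hypercohomology in homological degree $i$. A term $\cF$ of homological degree $q$ contributes to $\HH_i$ a subquotient of $H^{q-i}(\cF)$.

\begin{corollary}\label{cor:acyclic}
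Let $k\ge0$. The complex $\widehat\Pi_k$ has no cohomology in positive degrees. For $Z=X$, we have $\T_i(\Gamma_k)(V)=\HH_i(\cB(k))$ in weights less than $N$.
\end{corollary}

\begin{proof}
First take $Y=0$. By \eqref{eq:L}, the bundle $\cL$ is $(-1)$-regular, and $\Lie(\cL)(-2)$ is the sum of the odd bundle $R$ and a $0$-regular bundle. The associated graded of $\cB$ is then the tensor product of $\Lambda R$ and a $0$-regular bundle, so $\cB$ is $1$-regular. Hence $H^p(\widehat\Pi_k(V))=0$ for $p>0$, in weights less than $N$. As $N$ is arbitrary, the analytic functor $H^p(\widehat\Pi_k)$ is zero.

We may now evaluate this functor on $Z=X$. By Proposition \ref{prop:sheaf}(1), in weights less than $N$ the terms of $\cB(k)$ have no higher cohomology, and their sections form the complex $\Gamma_k(X)$.
\end{proof}

\subsection{The complex $\cL$}

From now on, $Z=X$.

\begin{proposition}\label{prop:L}
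The complex $\cL$ has a subcomplex $\cL'$ with the following properties.
\begin{enumerate}
\item The terms of $\cL'$ are $0$-regular and lie in homological degrees at least $2$.
\item The quotient $\cL/\cL'$ is quasi-isomorphic to the even bundle $\cH=\Lambda^2R(1)$, placed in homological degree $1$.
\item If $k\ge4$ and $\Sch_{\lambda'}W$ occurs in $\HH_2(\cL'(k-2))$, then $\lambda$ is thin.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $V$ is odd, $X_1$ and $dX_1$ are copies of $\Lambda^2W$, the latter being even, while $X_2$ and $dX_2$ are copies of $\Lambda^3W\otimes W$. By the end of the proof of Proposition \ref{prop:sheaf}, we may compute $\partial$ in $\Pi(X)$, discarding products and brackets of two elements of positive excess. From \eqref{eq:star} and \eqref{eq:inner}, we get
\begin{align*}
\partial w(x)&\equiv\tfrac12\{dx,dx\},&
\partial r(x,y)&\equiv\pm\tfrac12\{dx,w(x)\}\,dy,\\
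\partial\,dw(x)&\equiv-2x\,dx,&
\partial\,dr(x,y)&\equiv\pm\tfrac12\,dx\,\{dy,dw(x)\}.
\end{align*}
So in degrees $2,1,0$ the complex $\cL$ is the direct sum of the two rows
\begin{gather*}
\cS\otimes\Lambda^3W\otimes W(2)\to\cS\otimes\Lambda^2W(2)\to\cK_2,\\
\cS\otimes\Lambda^3W\otimes W(1)\to\cS\otimes\Lambda^2W(1)\to\cS\otimes R(2).
\end{gather*}
Up to nonzero scalars, the maps are composed of those in \eqref{eq:contr} and \eqref{eq:koszul}, as follows.

In the first row, the second map is onto, with kernel $\cK_3$. The first map is the composite
\[
\cS\otimes\Lambda^3W\otimes W(2)\twoheadrightarrow\cS\otimes\Lambda^3W(3)\twoheadrightarrow\cK_3.
\]
In the second row, the second map is onto, with kernel $\cS\otimes\Lambda^2R(1)$. The first map is the composite
\[
\cS\otimes W(1)\otimes\Lambda^3W\twoheadrightarrow\cS\otimes W(1)\otimes\Lambda^2R(1)\twoheadrightarrow\cK_1\otimes\Lambda^2R(1).
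\]
Hence the homology of $\cL$ is $0$ in degree $0$ and $\Lambda^2R(1)$ in degree $1$. Moreover, the $\cS$-module $\cZ$ of cycles of degree $2$ has a filtration with the four quotients
\begin{equation}\label{eq:four}
\cS\otimes W\otimes\Lambda^3R(1),\qquad \cK_2\otimes\Lambda^2R(1),\qquad \cS\otimes\Lambda^3W\otimes R(2),\qquad \cK_4.
\end{equation}
These are $0$-regular, as are the terms $\cL_q$ for $q\ge3$ by \eqref{eq:L}. So the subcomplex $\cL'=(\cdots\to\cL_4\to\cL_3\to\cZ)$ satisfies (1) and (2).

By (1), the group $\HH_2(\cL'(k-2))$ is a quotient of $H^0(\cZ(k-2))$, and by (2) it equals $\HH_2(\cL(k-2))$. We claim that it is annihilated by the subspace
\[
\Sym^2W\subset W\otimes H^0(\cO(1))\subset H^0(\cS).
\]
Take $\xi\in V$ and $s=d\xi$. The even derivation $D=D_{\xi,\xi}$ of $\Jord(X)$ commutes with $\partial$ and raises the weight by $2$. There is an odd derivation $h$, also raising the weight by $2$, with $D=\partial h+h\partial$. Indeed, we define $h$ on generators by induction on weight: $Dv-h\partial v$ is a cycle of weight at least $3$, hence the boundary of some element, which we take for $hv$.

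Both $D$ and $h$ act on $\Gamma(X)$ and on its localizations by Poisson derivations that preserve the order and raise the excess. So they induce $\cO$-linear operators on $\cL$, and $D$ acts by zero on its hypercohomology. By \eqref{eq:inner}, $D$ agrees with $\pm s\{s,-\}$ on $da$ for every Jordan element $a$. On each chart, these elements and the inverted coordinate generate the Poisson algebra \eqref{eq:local}, so the two derivations coincide. Thus $s\otimes s$ acts by zero, which proves the claim.

It now suffices to bound the coinvariants of $\Sym^2W$ in $H^0(\cZ(k-2))$. By regularity, sections are exact on the filtration of $\cZ(k-2)$, and coinvariants are right exact, so we may treat the quotients \eqref{eq:four} separately. The $a$-th of them has the form $\bigoplus_{j\ge0}M_j\otimes\cG(j)$. Here $M$ is a graded $\Sym W$-module generated by $M_0=\Lambda^aW$, and $\cG=\Lambda^{4-a}R(b)$ with $b=1,3,2,4$ for $a=1,2,3,4$.

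For $j\ge1$, since $\cG$ is $0$-regular, $M_j\otimes H^0(\cG(k-2+j))$ is spanned by the elements
\[
um\otimes u'u''g,\qquad u,u',u''\in W,\quad m\in M_{j-1},\quad g\in H^0(\cG(k-4+j)).
\]
In the coinvariants, this expression is skew-symmetric in $u,u'$ and symmetric in $u',u''$, so it vanishes. Only the part with $j=0$ remains, and it equals
\[
\Lambda^aW\otimes\Sch_{(k-2+b,\,1^{4-a})}W.
\]
By Pieri's rule, each constituent $\Sch_\nu W$ has $\nu_2\le2$ and $|\nu|-\nu_1\le4$. This says that $\nu'$ is thin.
\end{proof}

\subsection{The homology of $\Gamma_k$}

\begin{proposition}\label{prop:homology}
Let $k\ge4$.
\begin{enumerate}
\item The functor $\T_0(\Gamma_k)$ is zero or irreducible of type $(1^k)$.
\item The functor $\T_1(\Gamma_k)$ is zero or irreducible of type $(3,1^{k-2})$.
\item A partition that occurs in $\T_2(\Gamma_k)$ and is not thin occurs once. It is one of $(3,3,2)$, $(5,3)$, $(5,5)$ with $k=4$, or $(3,3,3)$ with $k=5$.
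\end{enumerate}
\end{proposition}

\begin{proof}
In characteristic zero, $\Sym$ and $\Lie$ preserve quasi-isomorphisms of bounded complexes of bundles. By Propositions \ref{prop:sheaf} and \ref{prop:L} and Corollary \ref{cor:acyclic}, in weights less than $N$ the module $\T_i(\Gamma_k)(V)$ is therefore a subquotient of
\[
\bigoplus_{m,l\ge0}\HH_i\bigl(\Sym^m\cN\otimes\Sym^l\cC\otimes\cO(k)\bigr),
\]
where
\[
\cN=\cH(-2)=\Lambda^2R(-1),\qquad \cC=\cL'(-2)\oplus\Lie_{\ge2}(\cH\oplus\cL')(-2).
\]
The terms of $\cC$ are $2$-regular and lie in homological degrees at least $2$. The bundle $\Sym^m\cN$ lies in degree $m$. By \cite[Sec.~2.3]{We},
\[
\Sym^m\cN=\bigoplus_\mu\Sch_\mu R(-m),
\]
where $\mu$ runs over the partitions of $2m$ all of whose columns have even length. Fix $i\in\{0,1,2\}$.

\emph{The terms with $l\ge1$.} A term $\cF$ of $\Sym^l\cC$ has homological degree $q\ge2l$, so it is $q$-regular. Its contribution is bounded by $H^{m+q-i}(\Sym^m\cN\otimes\cF(k))$. Resolve $\cF$ by sums of copies of $\cO(-q-j)$. We see that this group vanishes unless
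\[
H^p(\Sch_\mu R(b))\ne0,\qquad p=m+q+j-i,\quad b=k-m-q-j,
\]
for some $j\ge0$ and some $\mu$. Here $p\ge m$ and $b+p=k-i\ge2$. If $p\ge1$, then \eqref{eq:bott} requires $\mu_p\ge3$, so $2m\ge3p$, which is impossible. Hence $p=0$, which means that $m=0$, $l=1$ and $q=i=2$.

So the only contribution is $\HH_2(\cC(k))$. Its summand $\HH_2(\cL'(k-2))$ gives thin partitions by Proposition \ref{prop:L}. The other summand is a subquotient of
\[
H^0(\Lambda^2\cH(k-2))=H^0(\Sch_{(2,1,1)}R(k))=\Sch_{(k,2,1,1)}W,
\]
and the transpose of $(k,2,1,1)$ is thin.

\emph{The terms with $l=0$.} These give $H^p(\Sch_\mu R(k-m))$ with $p=m-i$. For $p=0$, we get $\Sch_{(k)}W$ if $i=0$, then $\Sch_{(k-1,1,1)}W$ if $i=1$, and $\Sch_{(k-2,2,2)}W\oplus\Sch_{(k-2,1^4)}W$ if $i=2$. The transposed partitions are $(1^k)$, $(3,1^{k-2})$ and two thin ones.

For $p\ge1$, formula \eqref{eq:bott} requires $\mu_p>k-i\ge\mu_{p+1}$. Then $p$ is the length of a column of $\mu$, so it is even, and
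\[
2p+2i=|\mu|\ge p(k-i+1).
\]
This forces $i=2$ and $p(k-3)\le4$. The following table lists all solutions.
\[
\begin{array}{|c|c|c|c|c|}
\hline
k&p&\mu&H^p&\text{transposed partition}\\
\hline
4&2&(4,4)&\Sch_{(3,3,2)}W&(3,3,2)\\
4&2&(3,3,1,1)&\Sch_{(2,2,2,1,1)}W&(5,3)\\
4&4&(3,3,3,3)&\Sch_{(2,2,2,2,2)}W&(5,5)\\
5&2&(4,4)&\Sch_{(3,3,3)}W&(3,3,3)\\
\hline
\end{array}
\]
Since $N$ is arbitrary, the proposition follows.
\end{proof}

\section{Generators of the ideal of special identities}\label{sec:generators}

\subsection{Generators as a right module}

\begin{proposition}\label{prop:iso}
For $k\ge4$, the map $B_k\to\Gamma_k$ is an isomorphism.
\end{proposition}

\begin{proof}
The module $\Gamma_k$ vanishes in weights less than $k$, so $dz_1\cdots dz_k$ has a nonzero class in $\T_0(\Gamma_k)$. By Proposition \ref{prop:homology}(1), the composite \eqref{eq:maps} is onto. Let $E_k$ be its kernel, which vanishes in weights at most $k$. By \eqref{eq:free}, we have $\T_0(E_k)\cong\T_1(\Gamma_k)$. By Proposition \ref{prop:homology}(2), any nonzero element of $E_k(k+1)$ generates $E_k$.

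The linearization of $x^2\wedge x\wedge z_1\wedge\dots\wedge z_{k-2}$ is nonzero. It maps to zero already in $B_k$, because the associative product of $x^2$ and $x$ is a Jordan element. So it generates $E_k$, and all of $E_k$ maps to zero in $B_k$.
\end{proof}

\begin{corollary}\label{cor:shapes}
A partition that occurs in $\T_0(\SI)$ is $(3,3,2)$, or $(3,3,3)$, or a thin partition with at least four rows. The first two occur at most once.
\end{corollary}

\begin{proof}
Let $\Rev\subset\Ass$ consist of the elements without constant term that are fixed by the reversal of words. As a right module, it is a direct summand of $\Ass$. Reversal acts on $B_k$ by $(-1)^{k(k-1)/2}$. So $\Rev/\SJord$ has a filtration, finite in each weight, whose quotients are the modules $B_k\cong\Gamma_k$ with $k\ge4$ and $k\equiv0,1\pmod4$. By \eqref{eq:shift}, there is an exact sequence
\[
\T_2(\Rev/\SJord)\to\T_0(\SI)\to\T_1(\Rev).
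\]
By Propositions \ref{prop:ass} and \ref{prop:homology}, a partition in the middle term is thin, or else is one of the four partitions of Proposition \ref{prop:homology}(3) and occurs once.

If $\lambda$ occurs in $\SI$, then a highest weight vector is a nonzero s-identity of multidegree $\lambda$. The theorems of Shirshov and Macdonald therefore exclude all partitions with at most three rows and $\lambda_3\le1$.
\end{proof}

\subsection{The case of one odd and three even generators}

Most thin partitions are excluded by a direct calculation.

\begin{proposition}\label{prop:three}
No partition $\lambda$ with $o(\lambda)\le3$ occurs in $\SI$.
\end{proposition}

\begin{proof}
We may assume that $n=|\lambda|\ge3$. The restriction of $\lambda$ to $S_{n-3}$ contains the sign representation. So it is enough to show that the free Jordan superalgebra on an odd generator $\xi$ and even generators $y_1,y_2,y_3$ contains no nonzero s-identity that is linear in each $y_i$.

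Let $L$ be the multiplication by $\xi$. We have $\xi\xi=0$, and $L^2=\frac12D_{\xi,\xi}$ is a derivation. For $n_1,n_2,n_3\ge0$, put $u_i=L^{n_i}y_i$, and for $\{i,j,l\}=\{1,2,3\}$ with $i<j$, put
\[
e_l=(u_iu_j)u_l,\qquad f_l=((u_iu_j)\xi)u_l.
\]
Up to sign, every nonzero monomial linear in $y_1,y_2,y_3$ has the form $L^a(L^b(u_iu_j)\,u_l)$. As $L^2$ is a derivation, these monomials lie in the span of the families $e_l$, $f_l$, $e_l\xi$, $f_l\xi$, where $(n_1,n_2,n_3)$ varies. We now use the linearized Jordan identity
\begin{multline*}
((a_1a_2)a_3)a_4+((a_2a_4)a_3)a_1+((a_1a_4)a_3)a_2\\
=(a_1a_2)(a_3a_4)+(a_1a_3)(a_2a_4)+(a_1a_4)(a_2a_3).
\end{multline*}
Evaluated at $(u_i,u_j,u_l,\xi)$, it expresses $e_l\xi$ through the families $e_1,e_2,e_3$. Evaluated at $(u_1,u_2,\xi,u_3)$, it expresses $f_3$ through $f_1$, $f_2$ and those families. So the seven families
\[
e_1,\quad e_2,\quad e_3,\quad f_1,\quad f_2,\quad f_1\xi,\quad f_2\xi
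\]
span the space in question. We shall show that their members are linearly independent in $\SJord$.

Send a Jordan element $a$ to the pair $(a,da)$ of elements of $\Pi$, and then set $\xi=0$, keeping the generator $s=d\xi$. By Proposition \ref{prop:double}, this map kills the s-identities. The image of $\xi$ is $(0,s)$, and pairs multiply by the rule
\[
(a,a')(b,b')=\bigl(ab\pm\tfrac12\{a',b'\},\ a'b\pm ab'\bigr).
\]
The entries lie in the free Poisson superalgebra on $s,y_i,dy_i$. By Lazard elimination, this algebra is $\mathbb{C}[s]\otimes\Sym(\mathfrak m)$, where $\mathfrak m$ is the free Lie superalgebra on the elements $\tau^my_i$ and $\tau^mdy_i$, with $\tau=\{s,-\}$ and $m\ge0$. Let $I$ be the ideal generated by $\mathfrak m$. We write $\sim$ for equality up to a nonzero scalar and a power of $s$.

The second entry of $u_i$ is $\sim v_i$, where $v_i=\tau^mdy_i$ if $n_i=2m$, and $v_i=\tau^my_i$ if $n_i=2m+1$. Different triples $(n_1,n_2,n_3)$ thus give different triples of free generators $(v_1,v_2,v_3)$. Modulo $I^2$, we find
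\[
e_l\equiv(0,0),\qquad f_l\sim(\{\{v_i,v_j\},v_l\},\,0),\qquad f_l\xi\sim(0,\,\{\{v_i,v_j\},v_l\}).
\]
The double brackets with $l=1,2$ are linearly independent. So a linear relation among the seven families can only involve $e_1,e_2,e_3$. Modulo $I^3$, the second entry of $e_l$ is $\sim\{v_i,v_j\}v_l$, and these products are linearly independent as well.
\end{proof}

\subsection{Cyclic symmetry}

Let $Q(n)$ be the quotient of $\SI(n)$ by all consequences of s-identities of smaller degree. It is a quotient of $\T_0(\SI)(n)$, and it vanishes for $n\le4$ by Proposition \ref{prop:three}.

\begin{proposition}\label{prop:cyclic}
For $n\ge5$, the action of $S_n$ on $Q(n)$ extends to $S_{n+1}$.
\end{proposition}

\begin{proof}
Label the output of an operation by $0$. Then $\Mag(n)$ has a basis of unrooted trivalent trees with leaves $0,\dots,n$, and $\Ass(n)$ has a basis of cyclic orders on these labels. The map $\Mag(n)\to\Ass(n)$ sends a tree to the average of the cyclic orders given by its planar structures. So its kernel $P(n)$ is an $S_{n+1}$-module.

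Since the Jordan identity has degree $4$, the space $Q(n)$ is the quotient of $P(n)$ by the consequences of $P(n-1)$. These are obtained by substituting a product of two variables for a variable, or by multiplying by a variable. Either operation splits one leaf into two, the second one at the leaf $0$. As $P(n-1)$ is stable under all permutations of its $n$ leaves, the consequences are spanned by all such splittings with all labellings by $0,\dots,n$. Hence they form an $S_{n+1}$-submodule.
\end{proof}

\begin{theorem}\label{th:main}
Over a field of characteristic zero, every special identity of Jordan algebras is a consequence of the identity $G_8$ of Glennie.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:shapes} and Proposition \ref{prop:three}, every partition that occurs in $Q$ belongs to the list
\begin{equation}\label{eq:list}
(3,3,2),\qquad(3,3,3),\qquad(a,b,1^j)\quad\text{with } a+b=6,\ a\ge b\ge1,\ j\ge2.
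\end{equation}
Let $\rho$ be a partition of $n+1$ that occurs in the $S_{n+1}$-module $Q(n)$. By the branching rule, removing any corner box from $\rho$ gives a partition in \eqref{eq:list}.

Suppose that one of these is of the third kind. Then $\rho$ has at least four rows, and its last row is a single box. Removing that box shows that $\rho$ is $(3,3,2,1)$, or $(3,3,3,1)$, or itself of the third kind. In the first two cases, removing another corner gives $(3,2,2,1)$ or $(3,3,2,1)$, respectively. In the third case, removing a corner outside the first column gives a partition $\lambda$ with $o(\lambda)=3$. None of these is in \eqref{eq:list}, a contradiction.

So the restriction of $\rho$ is just $(3,3,2)$ or just $(3,3,3)$. In particular, $\rho$ has only one corner, that is, it is a rectangle. Adding a box to $(3,3,3)$ never gives a rectangle. We conclude that $Q(n)=0$ for $n\ne8$. Hence $\SI(n)=0$ for $n<8$, and the ideal $\SI$ is generated by $\SI(8)=Q(8)$. By Corollary \ref{cor:shapes}, this $S_8$-module is zero or irreducible of type $(3,3,2)$. By Glennie's theorem \cite{Gl}, $G_8$ is a nonzero s-identity, so its linearization generates $\SI(8)$.
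\end{proof}

\begin{corollary}
For a Jordan algebra $J$ over a field of characteristic zero, the following are equivalent:
\begin{enumerate}
\item $J$ is a homomorphic image of a special Jordan algebra;
\item every three-generated subalgebra of $J$ is such an image;
\item $J$ satisfies $G_8=0$.
\end{enumerate}
A Jordan superalgebra over such a field is a homomorphic image of a special one if and only if it satisfies the super version of the linearization of $G_8$.
\end{corollary}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear. If (3) holds, the surjection $\Jord(J)\to J$ factors through the special algebra $\SJord(J)$ by Theorem \ref{th:main}. The theorem is a statement about operads, so the same argument applies to superalgebras.
\end{proof}

\begin{remark}
The following numerical check is not used in the proof. By Corollary \ref{cor:acyclic}, $\dim\Gamma_k(n)$ is the Euler characteristic of $\widehat\Pi_k(n)$. This works out to be the coefficient of $t^{n-k}$ in
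\[
\frac{(1+t)^{n-1}}{(1+t^3)^n}\prod_{i=1}^{n-1}(1+it^2).
\]
Subtracting these numbers for $k=4,5,8$ from $\dim\Rev(n)=n!/2$, we get
\[
\dim\SJord(n)=11,\ 55,\ 330,\ 2345,\ 19047\qquad(n=4,\dots,8).
\]
The values of $\dim\Jord(n)$ computed in \cite{DH} are $11$, $55$, $330$, $2345$, $19089$. The first nonzero difference is $42$, which is the dimension of the irreducible module of type $(3,3,2)$.
\end{remark}

\subsection{Positive characteristic}

We use characteristic zero throughout: for linearization, for complete reducibility and for Bott's theorem. Theorem \ref{th:main} implies the corresponding statement in any fixed degree for all sufficiently large characteristics, but it gives no bound that is uniform in the degree. We do not know whether the special identities have a finite basis over a field of odd characteristic.

\end{document}
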